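# Cohomology growth in the weight aspect for all semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Guerrero Sánchez and Souza for every semisimple group. The normalized dimensions of cohomology with coefficients in the irreducible representation of highest weight $\lambda$ converge to $\ell^2$-Betti numbers, with error $O(1/\min\lambda_i)$. We also obtain the optimal error along singular rays, and a power saving that is uniform over the whole dominant chamber. This gives power savings for cohomological automorphic forms of growing weight on all semisimple groups without discrete series. The same idea proves the conjecture of Ardakov and Wadsley that nonzero ideals in the rational Iwasawa algebra of a uniform group with simple Lie algebra have finite codimension.

## 1. Introduction

Let $G$ be a simply connected semisimple Chevalley group of dimension $d$, with $N$ positive roots. Let $Z$ be the centre of $G(\mathbb C)$. For a dominant weight $\lambda=\sum\lambda_i\omega_i$, let $W_\lambda$ be the irreducible representation of highest weight $\lambda$. Write $d_\lambda$ for its dimension and $\chi_\lambda$ for its central character.

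Let $A$ be a matrix over $\mathbb C[\Gamma]$, where $\Gamma\le G(\mathbb C)$ is finitely generated. Enlarge $\Gamma$ to contain $Z$, and put
$$\operatorname{rk}_\lambda A=\frac{\operatorname{rank}(A\mid W_\lambda)}{d_\lambda},\qquad \operatorname{rk}_\chi A=|Z|\operatorname{rk}_\Gamma(e_\chi A).$$
Here $e_\chi\in\mathbb C[Z]$ is the idempotent of a character $\chi$, and $\operatorname{rk}_\Gamma$ is the von Neumann rank. The number $\operatorname{rk}_\chi A$ is the twisted rank of [GS, §9]. It does not depend on $\Gamma$, and it is the usual von Neumann rank if $A$ is supported on a torsion-free subgroup.

Guerrero Sánchez and Souza [GS, Conjectures 1.1, 1.2, 2.4, 2.5] conjectured that
$$\operatorname{rk}_\lambda A-\operatorname{rk}_{\chi_\lambda}A=O(1/\min_i\lambda_i),$$
together with the corresponding statements for group cohomology. Their motivation is to improve the trivial bound $O(d_\lambda)$ for the number of cohomological automorphic forms of fixed level and weight $\lambda$.

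### Previous results

* For Bianchi forms of weight $k$, the trivial bound is $k^2$. It was improved to $k^2/\log k$ by Finis, Grunewald and Tirao [FGT], to $k^{5/3+\epsilon}$ by Marshall [M1], and to $k^{3/2+\epsilon}$ by Hu [Hu]. Fu [Fu] proved the sharp bound $k$. More generally, he saved a factor $\min\lambda_i$ for $\mathrm{SL}_2$ over any number field that is not totally real.
* For products of $\mathrm{SL}_2$, [GS] proves the conjectured limit. It proves the error term only after passing to a subgroup of finite index.
* For $\mathrm{GL}_3/\mathbb Q$ and weight $(k,0,-k)$, Marshall [M2] improved $k^3$ to $k^{3-4/27+\epsilon}$. He notes that his method does not reach $\mathrm{GL}_n$ for $n\ge4$.
* Zehavi [Ze] recently bounded the kernel of a nonzero element of the Iwasawa algebra of $\mathrm{Sp}_{2g}$ on $W_\lambda$ by $O((1+\|\lambda\|)^{2N-1}/d_\lambda)$. This saves a factor $\|\lambda\|$ when all the $\lambda_i$ are comparable. It saves nothing when $d_\lambda\le\|\lambda\|^{N-1/2}$, which happens on all singular rays and on some sequences with $\min\lambda_i\to\infty$.

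### New results

Call a set $I$ of nodes of the Dynkin diagram *admissible* if it meets every connected component. Put
$$m_I(\lambda)=1+\min_{i\in I}\lambda_i,\qquad m(\lambda)=\max_{I\text{ admissible}}m_I(\lambda).$$
For simple $G$ we have $m(\lambda)=1+\max_i\lambda_i\ge d_\lambda^{1/N}$.

Call a function $\varepsilon(\lambda)$ **small** if it satisfies both of the following conditions.

**(a)** For every admissible $I$ and every $b$, we have $\varepsilon(\lambda)=O(1/m_I(\lambda))$ on the set of weights with $\lambda_i\le b$ for all $i\notin I$. The implied constant may depend on $b$. In particular, $\varepsilon(\lambda)=O(1/(1+\min_i\lambda_i))$ for all dominant $\lambda$.

**(b)** We have $\varepsilon(\lambda)=O(m(\lambda)^{-1/(d+1)})$ for all dominant $\lambda$.

**Theorem A.** *For every $G$ and every matrix $A$ over $\mathbb C[G(\mathbb C)]$, the function $\operatorname{rk}_\lambda A-\operatorname{rk}_{\chi_\lambda}A$ is small.*

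**Corollary 1.** *Let $\Gamma\le G(\mathbb C)$ be of type $FP_{i+1}$ over $\mathbb C$. Then*
$$\frac{\dim H^i(\Gamma,W_\lambda)}{d_\lambda}-b_i^{\chi_\lambda}(\Gamma)$$
*is small. Here $b_i^\chi$ is the Betti number defined by $\operatorname{rk}_\chi$. It equals $b_i^{(2)}$ if $\Gamma$ is torsion-free.*

This proves all four conjectures of [GS], with no passage to a subgroup of finite index. They reduce to simply connected groups by [GS, Remark 2.6].

The theorem also covers singular weights, which the conjectures exclude. On a ray $\lambda_0+k\mu$, with $\mu$ dominant and nonzero on every simple factor, the error is $O(1/k)$. **This rate is optimal in Theorem A on every such ray.** Indeed, a nontrivial root element $u$ has $\operatorname{rk}_\chi(u-1)=1$, while its Jordan blocks on $W_{\lambda_0+k\mu}$ have size $O(k)$.

**Corollary 2.** *Let $\Gamma$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group whose real points have no discrete series. Then $\dim H^*(\Gamma,W_\lambda)/d_\lambda$ is small.*

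*For $n\ge3$, the number of cohomological cuspidal representations of $\mathrm{GL}_n/\mathbb Q$ of fixed level and weight $\lambda$ is*
$$O\Big(\min\Big\{\frac{d_\lambda}{1+\min_i\lambda_i},\ d_\lambda^{\,1-2/(n^3(n-1))}\Big\}\Big).$$
*For $\mathrm{GL}_3/\mathbb Q$ and weight $(k,0,-k)$, it is $O(k^2)$.*

**Corollary 3.** *In Corollary 1, suppose that $\Gamma$ is torsion-free and projects injectively to every simple factor. Then $\dim H^i(\Gamma,W_\lambda)/d_\lambda\to b_i^{(2)}(\Gamma)$ whenever $d_\lambda\to\infty$. The error is $O(1/k)$ on every ray $\lambda_0+k\mu$ with $\mu\neq0$ dominant.*

For a finite extension $K/\mathbb Q_p$, write $K[[H]]=K\otimes_{\mathbb Z_p}\mathbb Z_p[[H]]$. Theorem A rests on the following estimate, which holds for every prime $p$.

**Theorem B.** *Let $H$ be a closed uniform subgroup of $G(\mathbb Z_p)$, and let $0\ne x\in\mathbb Q_p[[H]]$. Then $\dim\ker(x\mid W_\lambda)/d_\lambda$ is small.*

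Ardakov and Wadsley proved that Verma modules are faithful over Iwasawa algebras, and conjectured that nonzero prime ideals have finite codimension when the group is simple [AW, §1.1]. Using Stanciu's affinoid Duflo theorem [St], Mann proved this for split groups of types $A$ and $D$, under restrictions on $p$ (see [Man]). We prove it for all types and all $p$, split or not.

**Theorem C.** *Let $H$ be a uniform pro-$p$ group whose $\mathbb Q_p$-Lie algebra is simple, and let $K/\mathbb Q_p$ be finite. Then every nonzero two-sided ideal of $K[[H]]$ has finite codimension.*

We do not know whether the exponent in (b) can be raised to $1$. We also do not claim that Corollary 2 is sharp: for $\mathrm{GL}_3/\mathbb Q$ the expected order is $k$.

### Method

A compact open subgroup of $G(\mathbb Q_p)$ has large stabilizers at rational points of a flag variety. At suitable points over a finite extension, a small such subgroup acts freely. A bounded measure on the group is then determined by its polynomial moments along a single orbit.

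Hence a nonzero Iwasawa element acts as a nonzero differential operator of infinite order. A Cauchy-type uniqueness theorem shows that this operator is injective on the sections divisible by a fixed polynomial, and these sections make up almost all of $W_\lambda$.

Several ingredients come from earlier work. The passage from $\mathbb C$ to $\mathbb Q_p$ follows [GS] and Farkas–Linnell [FL]. Compactness of the $p$-adic weight space was used by Fu. Reduction of lattices of integer-valued functions was used by Marshall. The route to Theorem C through Duflo's theorem and distribution algebras was proposed in [AW].

## 2. Four lemmas

Let $H$ be uniform, with ordered basis $g_1,\dots,g_e$, and put $b_i=g_i-1$. We use the following facts from [DDMS, Chapter 7].

* Elements of $\mathbb Z_p[[H]]$ are uniquely series $\sum c_\beta b^\beta$ with $c_\beta\in\mathbb Z_p$.
* The graded ring of $\mathbb F_p[[H]]$ for the augmentation filtration is $\operatorname{Sym}(H/H^p)=\mathbb F_p[X_1,\dots,X_e]$.

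It follows that $K[[H]]$ is a Noetherian domain. We regard it as the algebra of bounded $K$-valued measures on $H$. We write $\sigma(\bar x)$ for the leading form of a nonzero $\bar x\in\mathbb F_p[[H]]$.

**Lemma 1.** *Let $H'=H^{p^j}$. Every nonzero $x\in K[[H]]$ has a nonzero left multiple in $K[[H']]$.*

*Proof.* Let $\mathcal D$ be the division ring of fractions of $K[[H']]$. Right multiplication by $x$ on the finite-dimensional $\mathcal D$-space $\mathcal D\otimes_{K[[H']]}K[[H]]$ is injective, hence surjective. Solve $yx=1$ and clear denominators. ∎

**Lemma 2** (cf. Harris [Ha]). *If $0\ne\bar x\in\mathbb F_p[[H]]$ and $q=p^j$, then*
$$\dim\ker(\bar x\mid\mathbb F_p[H/H^q])\le \deg\sigma(\bar x)\cdot q^{e-1}.$$

*Proof.* The kernel and cokernel have equal dimension. The graded module of the cokernel is a quotient of $\mathbb F_p[X]/(X_1^q,\dots,X_e^q,\sigma(\bar x))$. This ring is spanned by the monomials with all exponents less than $q$ that are not divisible by the leading monomial of $\sigma(\bar x)$. Counting them gives the bound. ∎

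**Lemma 3.** *Let $\phi:H\to\mathbb C_p^n$ be continuous and injective. A bounded measure $\nu$ on $H$ with $\int\phi^\beta\,d\nu=0$ for all $\beta\in\mathbb Z_{\ge0}^n$ is zero.*

*Proof.* Polynomials in $\phi$ form a unital algebra that separates points. By Kaplansky's non-archimedean Stone–Weierstrass theorem [Ka], they are dense in $C(H,\mathbb C_p)$. ∎

**Lemma 4.** *Let $K_0/\mathbb Q_p$ be finite. Let $\mathcal V$ be a finite-dimensional $\mathbb Q_p$-space of polynomial maps $\mathbb A^n\to\mathbb A^{n'}$ defined over $K_0$. There are a finite extension $K/K_0$ and a point $z_0\in\mathcal O_K^n$ such that evaluation at $z_0$ is injective on $\mathcal V$.*

*Proof.* Let $D$ exceed all the degrees. Choose an integral element $t$ of degree at least $D^n$ over $K_0$, and take $z_0=(t,t^D,\dots,t^{D^{n-1}})$. Distinct monomials of degree less than $D$ take $K_0$-linearly independent values at $z_0$. ∎

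## 3. The big cell

Put $U_k=\ker(G(\mathbb Z_p)\to G(\mathbb Z/p^k))$. This group is uniform, with $U_k^p=U_{k+1}$, if $k\ge2$, and also if $k=1$ and $p$ is odd.

Fix an admissible $I$ throughout §§3–5, and put $\omega=\sum_{i\in I}\omega_i$. Let $P$ be the parabolic subgroup containing the negative Borel whose Levi factor $L$ has simple roots $\alpha_i$, $i\notin I$. Let $Y\cong\mathbb A^n_{\mathbb Z}$ be the unipotent radical of the opposite parabolic, with coordinates $z=(z_1,\dots,z_n)$. Multiplication $P\times Y\to G$ is an open immersion.

Let $V_\lambda$ be the irreducible representation of $L$ of highest weight $\lambda$, inflated to $P$. Put $\lambda'=\sum_{i\notin I}\lambda_i\omega_i$. Then $V_\lambda$ is the twist of $V_{\lambda'}$ by the character $\lambda-\lambda'$. Fix a basis of an $L$-stable $\mathbb Z_p$-lattice in $V_{\lambda'}$, and let $v$ be its rank.

By the Borel–Weil theorem, $W_\lambda$ is the space of regular maps $F:G\to V_\lambda$ with $F(qg)=qF(g)$ for $q\in P$. The group $G$ acts by right translation. Restriction to $Y$ gives an embedding $W_\lambda\subset\mathbb Q_p[z]^v$.

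For $0\le s<m_I(\lambda)$, multiplication of functions gives
$$W_{s\omega}\cdot W_{\lambda-s\omega}\subset W_\lambda. \tag{1}$$
The highest weight vector of $W_\omega$ restricts to $1$, and its nonvanishing locus in $P\backslash G$ is $Y$. So $1,z_1,\dots,z_n\in W_{c\omega}$ for some integer $c\ge1$. Therefore
$$\text{every polynomial of degree at most }e\text{ lies in }W_{ce\omega}. \tag{2}$$
For every positive root $\alpha$ we have $\langle\lambda+\rho,\alpha^\vee\rangle\ge m_I(\lambda)\langle\omega,\alpha^\vee\rangle$. Weyl's dimension formula then gives $d_{\lambda-s\omega}\ge(1-s/m_I(\lambda))^Nd_\lambda$, so
$$d_\lambda-d_{\lambda-s\omega}\le \frac{Ns}{m_I(\lambda)}\,d_\lambda. \tag{3}$$

Let $\mathcal A=\mathbb Z_p\langle z\rangle$, with its Gauss norm $\|\cdot\|$. For $g\in U_k$, the point $zg\in G(\mathcal A)$ lies in $PY$ modulo $p$. Hence it lies in $PY$, and we can write
$$zg=q(z,g)\,z^g,\qquad q(z,g)\equiv1,\quad z^g\equiv z\pmod{p^k}.$$
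The rule $z\mapsto z^g$ is a right action of $U_1$. It is isometric on $\mathcal O_K^n$ for every finite $K/\mathbb Q_p$. It defines a left action $g(f)=f(z^g)$ on $\mathcal A$. The action on $W_\lambda$ is
$$(gF)(z)=c_\lambda(g)F(z^g),\qquad c_\lambda(g)=c_{\lambda'}(g)\prod_{i\in I}j_i(g)^{\lambda_i}. \tag{4}$$
Here $c_\lambda(g)$ is the matrix of $q(z,g)$ on $V_\lambda$, and $j_i(g)=\omega_i(q(z,g))$. For $g\in U_k$, all of these are congruent to $1$ modulo $p^k$.

**Lemma 5 (free orbits).** *There are a finite extension $K/\mathbb Q_p$, an integer $a\ge0$ and a ball $\Omega=w_0+p^{a+1}\mathcal O_K^n\subset\mathcal O_K^n$ such that*
$$\|w^g-w\|\ge p^{-k-a}\qquad\text{for all }w\in\Omega,\ k>a,\ g\in U_k\setminus U_{k+1}.$$

*Proof.* Each $X\in\operatorname{Lie}G(\mathbb Q_p)$ defines a polynomial vector field $\xi_X$ on $Y$, with integral coefficients if $X$ is integral. The kernel of $X\mapsto\xi_X$ is an ideal contained in $\operatorname{Lie}P$. It is zero because $I$ is admissible.

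By Lemma 4, there is $w_0$ such that $X\mapsto\xi_X(w_0)$ is injective. So $\|\xi_X(w_0)\|\ge p^{-a}\|X\|$ for some $a$. The same inequality holds at each $w\in\Omega$, since $\|\xi_X(w)-\xi_X(w_0)\|\le p^{-a-1}\|X\|$.

Modulo $p^{2k}$, an element $g\in U_k\setminus U_{k+1}$ is given by a tangent vector $X$ of norm $p^{-k}$, and $w^g\equiv w+\xi_X(w)$. Since $k+a<2k$, the claim follows. ∎

Put $U=U_{a+2}$. In proving Theorem B we may replace $x$ by a nonzero left multiple, since this can only enlarge its kernels. By Lemma 1 and rescaling, we may therefore assume that
$$x\in\mathbb Z_p[[U]],\qquad 0\ne\bar x\in\mathbb F_p[[U]].$$

## 4. Proof of Theorem B: estimate (a)

### A skew Iwasawa algebra

Since $U_k$ acts trivially on $\mathcal A/p^k$, we can form the inverse limit of skew group rings
$$\mathcal S=\varprojlim_k\,(\mathcal A/p^k)\rtimes(U/U_k).$$
As a left $\mathcal A$-module, this is the module $\prod_\beta\mathcal A\,b^\beta$ of $\mathcal A$-valued measures on $U$. It acts on $\mathcal A$ by $tF=\int g(F)\,dt(g)$.

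The ring $\mathcal S$ is $p$-adically complete and has no $p$-torsion. In $\mathcal S/p=\mathbb F_p[z][[U]]$ the variables $z_i$ are central. The ring $\mathcal S/p$ is complete for the augmentation filtration, with graded ring $\mathbb F_p[z][X_1,\dots,X_d]$. Hence $\mathcal S/p$ and $\mathcal S$ are left and right Noetherian domains.

**Proposition 6 (uniqueness).** *Let $0\ne t\in\mathcal S$. There are a finite extension $K'/\mathbb Q_p$, a nonzero $f\in K'[z]$ and an integer $e$ such that every operator in $t\cdot1_v+p^eM_v(\mathcal S)$ is injective on $fK'[z]^v$.*

*Proof.* For a polynomial $F$, Taylor's formula gives
$$tF=\sum_\beta a_\beta\,\partial^\beta F,\qquad a_\beta=\frac1{\beta!}\int(z^g-z)^\beta\,dt(g).$$
Since $z^g\equiv z\pmod{p^2}$, we have $\|a_\beta\|\le p^{-|\beta|}$.

*Step 1: some $a_\beta$ is nonzero.* A nonzero element of $\mathcal A$ cannot vanish on the ball $\Omega$. So there is $w\in\Omega$ such that evaluating $t$ at $w$ gives a nonzero bounded measure $t_w$ on $U$. By Lemma 5, the map $g\mapsto w^g-w$ is injective. By Lemma 3, some moment
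$$\int(w^g-w)^\beta\,dt_w(g)=\beta!\,a_\beta(w)$$
is nonzero.

*Step 2: a dominant term.* Choose $\eta_1,\dots,\eta_n\in(p^{-1},1)$ such that $\log p,\log\eta_1,\dots,\log\eta_n$ are linearly independent over $\mathbb Q$. The numbers $\|a_\beta\|\eta^{-\beta}$ tend to zero, and the nonzero ones are distinct. They therefore have a maximum $\kappa>0$, attained at a unique index $\gamma$.

Choose $K'$ and $u\in\mathcal O_{K'}^n$ with $|a_\gamma(u)|=\|a_\gamma\|$. Put $f=(z-u)^\gamma$. Define a norm on $K'\langle z\rangle$ by
$$|F|_*=\max_\beta|\partial^\beta F(u)|\,\eta^\beta .$$
It has the following properties.

1. By Leibniz's rule, $|F_1F_2|_*\le|F_1|_*|F_2|_*$.
2. We have $|F|_*\le\|F\|$ and $|F-F(u)|_*\le(\max_i\eta_i)\|F\|$.
3. We have $|\partial^\beta F|_*\le\eta^{-\beta}|F|_*$.
4. If $f$ divides $F$, then $|\partial^\gamma F|_*=\eta^{-\gamma}|F|_*$. Indeed, in that case $\partial^\beta F(u)=0$ unless $\beta\ge\gamma$ componentwise.

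Let $F$ be a nonzero polynomial divisible by $f$, and write
$$tF=a_\gamma(u)\,\partial^\gamma F+(a_\gamma-a_\gamma(u))\,\partial^\gamma F+\sum_{\beta\ne\gamma}a_\beta\,\partial^\beta F .$$
The first term has norm $\kappa|F|_*$. Each of the finitely many other terms has strictly smaller norm. Hence $|tF|_*=\kappa|F|_*$. The same equality holds on $fK'[z]^v$, with the maximum norm.

*Step 3: perturbation.* The Taylor expansion of any $t'\in\mathcal S$ gives $|t'F|_*\le|F|_*$, because $\eta_i>p^{-1}$. So any $e$ with $p^{-e}<\kappa$ works. ∎

### Uniformity in the weight

Only finitely many $\lambda'$ occur in (a), so fix $\lambda'$. Formula (4) defines a cocycle $c_\lambda$ for all $(\lambda_i)_{i\in I}\in\mathbb Z_p^I$. The map $g\mapsto c_\lambda(g)g$ extends to a ring homomorphism
$$\pi_\lambda:\mathbb Z_p[[U]]\to M_v(\mathcal S).$$
As a measure, $\pi_\lambda(x)$ is $c_\lambda(g)\,dx(g)$. Thus $\pi_\lambda(x)\equiv x\cdot1_v\pmod p$, and $\pi_\lambda(x)\equiv\pi_\mu(x)\pmod{p^e}$ whenever $\lambda_i\equiv\mu_i\pmod{p^e}$ for all $i\in I$. For dominant integral $\lambda$, the element $x$ acts on $W_\lambda$ as $\pi_\lambda(x)$.

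Fix $\mu\in\mathbb Z_p^I$. The matrix $\pi_\mu(x)$ is injective on $(\mathcal S/p)^v$, since $\mathcal S/p$ is a domain. Hence it is injective on $\mathcal S^v$, and so it is invertible over the division ring of fractions of $\mathcal S$. Clearing denominators gives
$$T\pi_\mu(x)=t\cdot1_v,\qquad T\in M_v(\mathcal S),\quad 0\ne t\in\mathcal S.$$

Take $K',f,e$ from Proposition 6. If $\lambda\equiv\mu\pmod{p^e}$, then $T\pi_\lambda(x)$ is injective on $fK'[z]^v$. Hence so is $\pi_\lambda(x)$.

By (2), $f\in W_{s\omega}\otimes K'$ for some $s\geq 1$. If $m_I(\lambda)>s$, then (1) shows that $x$ is injective on the subspace $f\cdot(W_{\lambda-s\omega}\otimes K')$ of $W_\lambda\otimes K'$. By (3),
$$\dim\ker(x\mid W_\lambda)\le \frac{Ns}{m_I(\lambda)}\,d_\lambda .$$
This bound is trivial if $m_I(\lambda)\le s$. Finitely many of the neighbourhoods $\mu+p^e\mathbb Z_p^I$ cover $\mathbb Z_p^I$, so (a) follows. ∎

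## 5. Proof of Theorem B: estimate (b)

In this section all constants are independent of $\lambda'$. We find a lattice in $W_\lambda$ whose reduction is mostly built from regular representations of $U/U_k$.

Fix $k\ge a+2$, and let $B=w_0+p^{k+a}\mathcal O_K^n$. By Lemma 5, the stabilizer of $B$ in $U$ lies between $U_{k+a}$ and $U_k$. Let $B_1,\dots,B_M$ be the distinct translates of $B$, and let $\Omega_k$ be their union. Then $M=O(p^{kd})$. Let $D$ be the union of the $U_k$-translates of $B$. The sets $D^g$, for $g\in U/U_k$, are pairwise disjoint and cover $\Omega_k$.

**Lemma 7.** *For each $i$, there is a polynomial over $K$ of degree less than $M$ that is integral on $\Omega_k$ and reduces to the indicator function of $B_i$.*

*Proof.* Choose $w_i\in B_i$, and put $\delta_{ij}=\|w_i-w_j\|$. For $i\neq j$, this distance exceeds the radius of the balls. The product $\prod_{j\ne i}\delta_{ij}$ is independent of $i$, because $U$ permutes the balls transitively and isometrically.

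Choose coordinate functions $\ell_{ij}$ with $|\ell_{ij}(w_i-w_j)|=\delta_{ij}$, and put
$$f_i(z)=\prod_{j\ne i}\frac{\ell_{ij}(z-w_j)}{\ell_{ij}(w_i-w_j)}.$$
On $B_i$, each factor reduces to $1$. For $z\in B_l$ with $l\ne i$,
$$|f_i(z)|\le\frac{\|z-w_l\|}{\delta_{li}}\cdot\frac{\prod_{j\ne l}\delta_{lj}}{\prod_{j\ne i}\delta_{ij}}<1. \qquad∎$$

The elements of $W_\lambda\otimes K$ that map $\Omega_k$ into $\mathcal O_K^v$ form a $U$-stable lattice. Its reduction $\overline W_\lambda$ is a $d_\lambda$-dimensional space of functions $\Omega_k\to\mathbb F^v$, where $\mathbb F$ is the residue field of $K$. Since $c_\lambda\equiv1\pmod p$, the group $U$ acts on these functions by translation.

Put $s=cM$, and suppose that $s<m_I(\lambda)$. By (1), (2) and Lemma 7,
$$\overline W_{\lambda-s\omega}\ \subset\ E:=\bigoplus_{g\in U/U_k}1_{D^g}\,\overline W_{\lambda-s\omega}\ \subset\ \overline W_\lambda .$$
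The representation $E$ is induced from the representation $1_D\overline W_{\lambda-s\omega}$ of $U_k$. Since $U_k$ is pro-$p$, the latter has only trivial composition factors. So $E$ has a filtration whose quotients are copies of $\mathbb F[U/U_k]$.

By Lemma 2, $\dim\ker(\bar x\mid E)=O(p^{-k}\dim E)$. By (3), the codimension of $E$ in $\overline W_\lambda$ is at most $Ns\,d_\lambda/m_I(\lambda)$. Reduction can only increase the dimension of a kernel, so
$$\frac{\dim\ker(x\mid W_\lambda)}{d_\lambda}=O\Big(p^{-k}+\frac{p^{kd}}{m_I(\lambda)}\Big).$$

Choose $k$ with $p^k\le m_I(\lambda)^{1/(d+1)}<p^{k+1}$. The conditions $k\ge a+2$ and $s<m_I(\lambda)$ hold once $m_I(\lambda)$ is large. We obtain the bound $O(m_I(\lambda)^{-1/(d+1)})$. There are only finitely many sets $I$, so (b) follows. This completes the proof of Theorem B. ∎

## 6. Proof of Theorem A and the corollaries

### Passing to $\mathbb Q_p$

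Fix $A$, $\Gamma\supset Z$ and $\chi$. Choose a finitely generated ring $S\subset\mathbb C$ such that $\Gamma\subset G(S)$. Enlarge it to contain the coefficients of $A$, the $|Z|$-th roots of unity and $1/(2|Z|)$.

By Cassels' theorem [Ca], $S$ embeds in $\mathbb Z_p$ for some prime $p$. Necessarily $p\nmid2|Z|$. We regard $\Gamma$ as a subgroup of $\mathcal G=G(\mathbb Z_p)$. This does not change the rank of $A$ on $W_\lambda$, which is defined over $\mathbb Q$.

Put $\Lambda=\mathbb Q_p[[U_1]]$, and let $\mathcal D$ be its division ring of fractions. The ring $R=e_\chi\mathbb Q_p[[\mathcal G]]$ is a crossed product $\Lambda*\Delta$, where $\Delta=\mathcal G/ZU_1$ is finite. Its Ore localization at $\Lambda\setminus0$ is the Artinian ring $Q=\mathcal D*\Delta$.

**Lemma 8.** *The ring $Q$ is simple.*

*Proof.* Given $0\ne x\in\Lambda$, scale $x$ by a power of $p$ so that it is integral with nonzero reduction, and take the leading form of that reduction. This map is multiplicative. It extends to a homomorphism
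$$\sigma:\mathcal D^\times\to\operatorname{Frac}(\operatorname{Sym}(U_1/U_2))^\times .$$
The target is abelian, so $\sigma$ is invariant under inner automorphisms. For $u\in U_1\setminus U_2$, the element $\sigma(u-1)$ is the class of $u$ in $U_1/U_2=\operatorname{Lie}G(\mathbb F_p)$.

Suppose that $g\in\mathcal G$ induces an inner automorphism of $\mathcal D$. Then $g$ acts trivially on $\operatorname{Lie}G(\mathbb F_p)$. So its reduction is central, and $g\in ZU_1$. Thus every nontrivial element of $\Delta$ acts by an outer automorphism.

In a nonzero ideal of $Q$, choose a nonzero element $y$ of minimal support, normalized to have coefficient $1$ at the identity. Its commutators with $\mathcal D$ have smaller support, so they vanish. Every element of its support therefore acts by an inner automorphism. Hence $y=1$. ∎

### Proof of Theorem A

By Lemma 8, $Q$ is a ring of $l\times l$ matrices over a division ring. So the sum of $l$ copies of any finitely generated $Q$-module is free. In particular, the kernel, image and cokernel of $A^{\oplus l}$ over $Q$ are free. Thus $A^{\oplus l}$ is equivalent over $Q$ to $\operatorname{diag}(1_t,0)$ for some $t$.

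Clearing denominators gives square matrices $B_1,B_2,B_1',B_2'$ over $R$, and nonzero $x_0,x_1,x_2\in\Lambda$, such that
$$B_1A^{\oplus l}B_2=\begin{pmatrix}x_01_t&0\\0&0\end{pmatrix},\qquad B_1'B_1=x_1\cdot1,\qquad B_2'B_2=x_2\cdot1 .$$
Consequently, for every nonzero finite-dimensional $R$-module $W$,
$$\Big|\frac{\operatorname{rank}(A\mid W)}{\dim W}-\frac tl\Big|\le C\sum_{j=0}^2\frac{\dim\ker(x_j\mid W)}{\dim W}, \tag{5}$$
where $C$ depends only on the sizes of the matrices.

First take $W=e_\chi\mathbb Q_p[\mathcal G/U_k]$. As a $U_1$-module, this is a sum of copies of $\mathbb Q_p[U_1/U_k]$. By Lemma 2, the right side of (5) tends to $0$ as $k\to\infty$. The normalized rank on the left is $|Z|$ times the normalized rank of $e_\chi A$ on $\mathbb C[\Gamma/(\Gamma\cap U_k)]$.

Lück approximation over $\mathbb C$ [JZ] states that normalized ranks along a chain of normal subgroups of finite index with trivial intersection converge to the von Neumann rank. Hence $t/l=\operatorname{rk}_\chi A$.

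Now take $W=W_\lambda$ with $\chi_\lambda=\chi$ in (5), and apply Theorem B to $x_0,x_1,x_2$. There are only finitely many $\chi$, so Theorem A follows. ∎

### Proof of Corollary 1

Choose a free resolution of $\mathbb C$ over $\mathbb C[\Gamma]$ with finite ranks $n_j$ for $j\le i+1$. Let $A_j$ be the matrices of its differentials, with $A_0=0$. Then
$$\dim H^i(\Gamma,W_\lambda)/d_\lambda=n_i-\operatorname{rk}_\lambda A_i-\operatorname{rk}_\lambda A_{i+1}.$$
The same expression with $\operatorname{rk}_\chi$ is $b_i^\chi(\Gamma)$. Apply Theorem A. ∎

### Proof of Corollary 2

Restriction to a subgroup of finite index is injective on cohomology with complex coefficients. So we may assume that $\Gamma$ is torsion-free and lifts to the simply connected complex group.

The group $\Gamma$ then has a finite classifying space [BS]. When there is no discrete series, all $\ell^2$-Betti numbers of cocompact lattices vanish [Ol]. By proportionality [Ga], the same holds for all lattices. Corollary 1 gives the first assertion.

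For $\mathrm{GL}_n$ and a fixed algebraic coefficient system, each representation being counted contributes a nonzero summand to cuspidal cohomology. Cuspidal cohomology injects into $\bigoplus_jH^*(\Gamma_j,W_\lambda)$ [Bo], where the $\Gamma_j$ are finitely many arithmetic subgroups of $\mathrm{SL}_n(\mathbb Q)$ that depend only on the level.

The group $\mathrm{SL}_n(\mathbb R)$ has no discrete series for $n\ge3$. The stated bounds follow from $N(d+1)=n^3(n-1)/2$ and, for $n=3$, from $d_\lambda=(k+1)^3$. ∎

### Proof of Corollary 3

Let $I$ be any nonempty set of nodes, and fix the $\lambda_i$ with $i\notin I$. Let $G'$ be the product of the simple factors that meet $I$. Then $\Gamma$ embeds in $G'(\mathbb C)$. Moreover $W_\lambda=W'\otimes E$, where $W'$ is an irreducible representation of $G'$ and $E$ is a fixed representation of $\Gamma$.

Replace each group element $g$ in a matrix $A$ by the block $E(g)g$, and call the result $A_E$. The rank of $A$ on $W_\lambda$ equals the rank of $A_E$ on $W'$. Since $\Gamma$ is sofic, $\operatorname{rk}_\Gamma A_E=\dim E\cdot\operatorname{rk}_\Gamma A$ by [BJ].

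Theorem A for $G'$ now gives the error $O(1/m_I(\lambda))$, which proves the statement about rays. Any sequence with $d_\lambda\to\infty$ has a subsequence on which each $\lambda_i$ is either constant or tends to infinity. This proves the convergence. ∎

## 7. Proof of Theorem C

Let $\mathfrak h$ be the Lie algebra of $H$, and put $\mathfrak g=\mathfrak h\otimes\mathbb C_p$. Fix a Chevalley basis $\{f_\alpha,h_i,e_\alpha\}$ of $\mathfrak g$, defined over a finite extension of $\mathbb Q_p$. In this section, $G$ is the corresponding Chevalley group and $r$ is its rank.

Let $\mathcal U$ be the enveloping algebra of $\mathfrak g$, with centre $\mathcal Z$ and degree filtration $\mathcal U_{\le k}$. Use Poincaré–Birkhoff–Witt monomials $X^\beta$ in the order $f,h,e$. For $R\ge1$, put
$$\Big\|\sum c_\beta X^\beta\Big\|_R=\max|c_\beta|R^{|\beta|}.$$
This norm is submultiplicative. The completions $\mathcal U_R$ decrease as $R$ grows. On $\mathcal U_R$, the adjoint action of $P\in\mathcal U$ has norm at most $\|P\|_1$, and $G(\mathcal O_{\mathbb C_p})$ acts by isometries.

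Write $L(\mu)$ for the simple module of highest weight $\mu$. We use three classical theorems.

* Each adjoint isotypic component of $\mathcal U$ is a finitely generated $\mathcal Z$-module (Kostant; see [Di, Chapter 8]).
* A prime ideal of $\mathcal U$ that meets $\mathcal Z$ in a maximal ideal is primitive [Di, §8.5].
* Every primitive ideal of $\mathcal U$ is the annihilator of some $L(\mu)$ (Duflo [Du]).

Let $E_\tau$ be the projection of $\mathcal U$ onto its adjoint isotypic component of highest weight $\tau$. Write $\mathcal Z=\mathbb C_p[u_1,\dots,u_r]$, where the $u_i$ have homogeneous Harish-Chandra images.

**Lemma 9.** *There is a constant $C\ge1$ with the following properties.*

1. *Each $u\in\mathcal Z\cap\mathcal U_{\le k}$ is a polynomial in the $u_i$ of degree at most $k$, with coefficients bounded by $C^k\|u\|_1$.*
2. *For all $\tau$ and $k$, there is $P_{\tau,k}\in\mathcal Z$ with $\|P_{\tau,k}\|_1\le C^k$ such that $\operatorname{ad}P_{\tau,k}=E_\tau$ on $\mathcal U_{\le k}$.*

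*Proof.* The Harish-Chandra isomorphism $\psi$ discards the monomials involving root vectors and substitutes $h_i-1$ for $h_i$. So it increases neither degree nor norm.

The map $(\psi(u_i))_i:\mathbb A^r\to\mathbb A^r$ is finite and surjective, so the preimage of the unit polydisc is bounded. Suppose that $\phi=\Phi(\psi(u_1),\dots,\psi(u_r))$ has degree at most $k$. Then $\deg\Phi\le k$. Comparing suprema shows that the Gauss norms satisfy $\|\Phi\|\le C_0^k\|\phi\|$ for a constant $C_0$. This proves 1.

For 2, we may assume that $k\ge1$ and that $\tau$ occurs in $\mathcal U_{\le k}$. There is a fixed integer $c$ such that, for every highest weight $\nu$ in $\mathcal U_{\le k}$, the Weyl orbit of $\nu+\rho$ lies in the integer box $[-ck,ck]^r$.

Take the Lagrange polynomial that is $1$ at $\tau+\rho$ and $0$ at the other points of this box. It has degree $2ckr$. Its denominator is a product of $r$ terms $i!\,j!$ with $i+j=2ck$, so its norm is at most $p^{2ckr}$.

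Sum its Weyl translates. Since $\tau+\rho$ is regular, the resulting invariant polynomial is $1$ at $\tau+\rho$ and $0$ at the other points $\nu+\rho$. Let $P_{\tau,k}$ be its preimage under $\psi$. The estimate for $\Phi$ above gives $\|P_{\tau,k}\|_1\le C^k$, for a suitable $C$. ∎

The next proposition is our substitute for an affinoid Duflo theorem.

**Proposition 10.** *Let $\mathcal I$ be a closed two-sided ideal of infinite codimension in $\mathcal U_R$. There are a weight $\mu$ that is not dominant integral, and radii $R''\ge R'\ge\max(R,|\mu(h_1)|,\dots,|\mu(h_r)|)$, such that $\mathcal I\cap\mathcal U_{R''}$ lies in the closure of $\operatorname{Ann}_{\mathcal U}L(\mu)$ in $\mathcal U_{R'}$.*

*Proof. Step 1: isotypic components.* Let $y\in\mathcal U_{CR}$. Write $y=\sum y_k$, where $y_k$ collects the monomials of degree $k$. By Lemma 9,
$$\|E_\tau y_k\|_R\le C^k\|y_k\|_R=\|y_k\|_{CR}\to0,$$
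uniformly in $\tau$. For each $k$, only finitely many $\tau$ occur. So $E_\tau y:=\sum_kE_\tau y_k$ converges, and $y=\sum_\tau E_\tau y$ in $\mathcal U_R$.

The same estimate, applied to $\operatorname{ad}(P_{\tau,k})\sum_{j>k}y_j$, shows that $E_\tau y=\lim_k\operatorname{ad}(P_{\tau,k})y$. In particular, if $y\in\mathcal I$, then $E_\tau y\in\mathcal I$.

*Step 2: we may assume that $\mathcal I\cap\mathcal Z$ has finite codimension in $\mathcal Z$.* Suppose that it does not. Choose a power $s\ge1$ of $p$ with $s\ge\|u_i\|_R$ for all $i$. Let $\mathcal T$ be the Tate algebra in the variables $u_i$ on the polydisc of radius $s$. There is a continuous homomorphism $\iota:\mathcal T\to\mathcal U_R$.

The affinoid algebra $\mathcal T/\iota^{-1}(\mathcal I)$ is infinite-dimensional. By Noether normalization, it has uncountably many characters. Choose one, $\theta$, whose restriction to $\mathcal Z$ is not the central character of a finite-dimensional module.

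Put $R_1=sC^2R$. By Lemma 9, $E_0$ extends to a continuous map $\mathcal U_{R_1}\to\mathcal T$. This map is $\mathcal Z$-linear and kills commutators. The functional $\operatorname{tr}=\theta\circ E_0$ satisfies $\operatorname{tr}(1)=1$, and it vanishes on $\mathcal I\cap\mathcal U_{R_1}$ by Step 1. Hence
$$\mathcal I'=\{y\in\mathcal U_{R_1}:\operatorname{tr}(y\,\mathcal U_{R_1})=0\}$$
is a proper closed two-sided ideal. It contains $\mathcal I\cap\mathcal U_{R_1}$ and $\ker(\theta|_{\mathcal Z})$. By the choice of $\theta$, it has infinite codimension. Replace $(\mathcal I,R)$ by $(\mathcal I',R_1)$.

*Step 3.* The ideal $\mathfrak a=\mathcal I\cap\mathcal U$ has infinite codimension, because $\mathcal U$ is dense in $\mathcal U_R$. In a Noetherian algebra, every proper ideal contains a product of prime ideals that contain it, and products of ideals of finite codimension have finite codimension. So $\mathfrak a$ lies in a prime ideal of infinite codimension.

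By Step 2, this prime meets $\mathcal Z$ in a maximal ideal. It is therefore $\operatorname{Ann}L(\mu)$ for some $\mu$, and $\mu$ is not dominant integral.

Choose $R'$ as in the statement, and put $R''=CR'$. Let $\bar{\mathfrak a}$ be the closure of $\mathfrak a$ in $\mathcal U_{R'}$. It is contained in $\mathcal I$. By Kostant's theorem and Step 2, $E_\tau\mathcal U$ is finite-dimensional modulo $\mathfrak a$. So $E_\tau\mathcal U+\bar{\mathfrak a}$ is closed.

Let $y\in\mathcal I\cap\mathcal U_{R''}$. By Step 1 at radius $R'$,
$$E_\tau y\in\mathcal I\cap(E_\tau\mathcal U+\bar{\mathfrak a})=\bar{\mathfrak a}.$$
Summing over $\tau$ gives $y\in\bar{\mathfrak a}$. ∎

### From a prime ideal to a closed ideal

By the remark on Noetherian algebras in Step 3, it suffices to prove Theorem C for prime ideals. Suppose that $J\ne0$ is a prime ideal of $\Lambda=K[[H]]$ and that $M=\Lambda/J$ is infinite-dimensional. We derive a contradiction.

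We use the following results of Schneider and Teitelbaum [ST, §§3–4]. The distribution algebra $D(H,K)$ is faithfully flat over $\Lambda$. It is the Fréchet–Stein limit of Noetherian Banach algebras $D_\varrho$. Each $D_\varrho$ is flat over $\Lambda$, contains $K[H]$ as a dense subalgebra, and contains $\mathfrak h$ through the logarithm series.

It follows that $D_\varrho\otimes_\Lambda M=D_\varrho/D_\varrho J$ is nonzero for some $\varrho$. The left ideal $D_\varrho J$ is closed, so it is two-sided by density.

The map $M\to D_\varrho\otimes M$ is injective. To see this, let $M'$ be its kernel, a two-sided ideal of $M$. The map $D_\varrho\otimes M'\to D_\varrho\otimes M$ is zero, and it is injective by flatness. So $D_\varrho\otimes M'=0$. If $M'\ne0$, then $M'$ contains a regular element by Goldie's theorem, and hence a left submodule isomorphic to $M$. Flatness would then give $D_\varrho\otimes M=0$, which is false.

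Let $\mathcal B=\mathbb C_p\widehat\otimes_K(D_\varrho/D_\varrho J)$. For large $R$, the map $\mathfrak h\to\mathcal B$ extends to a continuous homomorphism $\varphi:\mathcal U_R\to\mathcal B$. For $g$ in a small open subgroup, $\exp(\log g)$ converges in $\mathcal U_R$, and $\varphi$ sends it to the image of $g$.

If $\varphi$ had finite-dimensional image, then so would $\mathbb C_p[H]$. By density, $\mathcal B$ would be finite-dimensional. This is impossible, because $\mathcal B$ contains $\mathbb C_p\otimes_KM$. So Proposition 10 applies to $\mathcal I=\ker\varphi$. Let $\mu,R',R''$ be as given there.

### The moment argument

Choose a simple root $\alpha$ with $\mu(h_\alpha)\notin\mathbb Z_{\ge0}$. Let $e_\alpha^*$ be the coordinate function on $\mathfrak g$ dual to $e_\alpha$.

Since $\mathfrak h$ is simple, the $G$-orbit of any nonzero $X\in\mathfrak h$ spans $\mathfrak g$. So the function $\gamma\mapsto e_\alpha^*(\operatorname{Ad}(\gamma)X)$ on $G$ is nonzero. Pull these functions back along a dominant map $\mathbb A^n\to G$ given by a product of root subgroups, and apply Lemma 4. We obtain $\gamma\in G(\mathcal O_{\mathbb C_p})$ such that
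$$X\mapsto e_\alpha^*(\operatorname{Ad}(\gamma)X)\quad\text{is injective on }\mathfrak h. \tag{6}$$

Let $v$ be a highest weight vector of $L(\mu)$. Let $v^*$ be the functional that takes the value $1$ on $v$ and vanishes on the other weight spaces. The functional $y\mapsto v^*(yv)$ kills every monomial involving root vectors, and sends $h^\beta$ to $\mu(h)^\beta$. So it is continuous for $\|\cdot\|_{R'}$. Hence each functional
$$\ell_j(y)=v^*\big((\operatorname{Ad}(\gamma)y)\,f_\alpha^{\,j}v\big),\qquad j\ge0,$$
extends continuously to $\mathcal U_{R'}$. These functionals vanish on the $G$-stable ideal $\operatorname{Ann}L(\mu)$. By Proposition 10, they vanish on $\mathcal I\cap\mathcal U_{R''}$.

Take $H'=H^{p^k}$ with $k$ large. For $g\in H'$, the Campbell–Hausdorff formula and the inverse function theorem give
$$\operatorname{Ad}(\gamma)\exp(\log g)=\exp X^-(g)\,\exp X^0(g)\,\exp X^+(g)$$
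in $\mathcal U_{R''}$. Here $X^-,X^0,X^+$ are analytic functions with values in the three parts of the triangular decomposition. Their sum agrees with $\operatorname{Ad}(\gamma)\log g$ to first order.

Put $\zeta(g)=e_\alpha^*(X^+(g))$. By (6), the differential of $\zeta$ at $1$ is injective. After increasing $k$, the function $\zeta:H'\to\mathbb C_p$ is therefore injective.

The only way to write $j\alpha$ as a sum of positive roots is $\alpha+\dots+\alpha$. Also $e_\alpha^jf_\alpha^jv=j!\prod_{i=0}^{j-1}(\mu(h_\alpha)-i)\,v$. Hence
$$\ell_j(\exp(\log g))=\exp\big(\mu(X^0(g))\big)\,\zeta(g)^j\prod_{i=0}^{j-1}(\mu(h_\alpha)-i).$$
The last product is nonzero by the choice of $\alpha$.

By Lemma 1, there is a nonzero $x\in J\cap K[[H']]$. The element $\int\exp(\log g)\,dx(g)$ of $\mathcal U_{R''}$ is sent by $\varphi$ to the image of $x$, which is zero. So it lies in $\mathcal I$, and every $\ell_j$ kills it. Thus
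$$\int_{H'}\zeta(g)^j\,\exp\big(\mu(X^0(g))\big)\,dx(g)=0\qquad\text{for all }j\ge0.$$
By Lemma 3, the measure $\exp(\mu(X^0(g)))\,dx(g)$ is zero. The exponential factor is continuous and nowhere zero, so $x=0$. This contradiction proves Theorem C. ∎
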